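\documentclass[11pt,leqno]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath,fullpage}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\In}{\operatorname{In}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\app}{{\rm app}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Large Modulations and Strong Shocks of Wave Trains\\ in Reaction Diffusion Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider wave trains whose wavenumber is modulated slowly, but by an amount of order one. Howard and Kopell proposed in 1977 that such solutions obey a scalar conservation law, Whitham's equation, whose shocks are resolved by the defects now called sinks. We prove this for uniformly continuous wavenumber profiles of arbitrary amplitude, assuming that the wave trains and sinks are spectrally stable. The result holds through the formation of shocks and their growth to arbitrary strength. It continues through a collision of two strong shocks if the two sinks merge, and an example shows that spectral stability alone is not enough at that point. For weakly dispersive families we prove validity for all data and all times, with no assumption on sinks. As a consequence, we obtain convergence to a wave train for a class of subharmonic perturbations whose amplitude is of order one, uniformly in the period.
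\end{abstract}

\section{Introduction}

This paper concerns large, slow modulations of wave trains in the system
\begin{equation}\label{rd}
u_t=Du_{xx}+f(u),\qquad x\in\R,\quad u\in\R^n,
\end{equation}
where $D$ is symmetric positive definite and $f$ is smooth. We assume that bounded sets of data in $L^\infty$ produce solutions that are uniformly bounded for $t\ge0$. This can be arranged by changing $f$ outside a large ball. Wave trains come in smooth families
\[
\Phi_{\vartheta,k}(x,t)=\phi(\vartheta+kx-\omega(k)t;k),\qquad k\in I,
\]
where $I\subset(0,\infty)$ is an open interval and $\phi(\cdot;k)$ has minimal period $2\pi$.

\begin{definition}
A wave train is \emph{diffusively spectrally stable} if its Bloch operators
\[
\mathcal L_\xi=k^2D(\partial_\vartheta+i\xi)^2+\omega(\partial_\vartheta+i\xi)+f'(\phi),\qquad|\xi|\le\tfrac12,
\]
acting on $2\pi$-periodic functions, satisfy $\operatorname{Re}\sigma(\mathcal L_\xi)\le-c\xi^2$ for some $c>0$, and the only spectrum of $\mathcal L_0$ on the imaginary axis is a simple eigenvalue at zero.
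\end{definition}

Following Schneider \cite{S}, this condition has been shown to imply nonlinear stability under localized perturbations, phase offsets \cite{IS,JNRZ,SSSU}, bounded perturbations \cite{dR} and bounded phase modulations \cite{AdR}. Johnson and Perkins \cite{JP} treated perturbations whose period is $N$ wavelengths, uniformly in $N$. In all of these results the local wavenumber stays close to a single value, and even small wavenumber offsets are listed as open in \cite{AdR}.

A large domain, however, leaves room for the wavenumber to range over the whole stable band. The natural data are
\begin{equation}\label{data}
\big\|u^\eps(\cdot,0)-\phi\big(\eps^{-1}\Theta_0(\eps\,\cdot);K_0(\eps\,\cdot)\big)\big\|_{L^\infty}\le\delta_*,\qquad K_0=\Theta_0',
\end{equation}
with $\eps\to0$ and $K_0$ of order-one amplitude. Howard and Kopell \cite{HK} argued that on the scale $(X,T)=\eps(x,t)$ the wavenumber obeys Whitham's equation
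\begin{equation}\label{whitham}
K_T+\omega(K)_X=0,
\end{equation}
and that its shocks are realized by special solutions of \eqref{rd}. Doelman, Sandstede, Scheel and Schneider \cite{DSSS} justified \eqref{whitham} before shocks form. They also constructed the special solutions for weak shocks and proved their stability. Sandstede and Scheel \cite{SS} showed that spectrally stable sinks of any strength are stable under localized perturbations. To our knowledge, no published result follows a solution of \eqref{rd} through the formation of a strong shock. That is the aim here.

\begin{definition}\label{D:sink}
Let $k_->k_+$. A \emph{sink} is a smooth function $U(\vartheta_-,\vartheta_+)$, unchanged when $2\pi$ is added to both arguments, with two properties. First, $U(\theta_-,\theta_+)$ solves \eqref{rd} for all affine phases $\theta_\pm=\vartheta_\pm+k_\pm x-\omega(k_\pm)t$. Second, $U-\phi(\vartheta_\pm;k_\pm)$ and its derivatives decay exponentially as $\vartheta_--\vartheta_+\to\pm\infty$.

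The line $\theta_-=\theta_+$ is the \emph{core}; it moves with the Rankine--Hugoniot speed. The sink is \emph{spectrally stable} if, for all small $\nu>0$, its linearized flow decays exponentially, uniformly in $\vartheta_\pm$, in the supremum norm with weight $e^{\nu\dist(x,{\rm core})}$.
\end{definition}

Generically a sink is time-periodic in the frame of its core, and stability is the usual condition on the Floquet spectrum in a weighted space \cite{DSSS,SS}. We write $\W(J)$ for the set of wave trains with wavenumbers in $J$. For a finite set $\Sigma$, we let $\F(\Sigma)$ consist of $\W(\Sigma)$ and all the sink solutions $U(\theta_-,\theta_+)$ with $k_\pm\in\Sigma$. Our hypotheses are the following.

\begin{itemize}
\item[(H1)] The wave trains with $k\in I$ are diffusively spectrally stable, and $\omega''>0$ on $I$.
\item[(H2)] For each pair $k_->k_+$ in $I$ a spectrally stable sink is given. It depends continuously on the pair, with locally uniform exponential bounds. As the pair tends to $(k,k)$, all locally uniform limits of the corresponding solutions lie in $\W(k)$.
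\end{itemize}

The case $\omega''<0$ follows by reflection. For weak sinks, (H2) is the situation found in \cite{DSSS} under generic conditions.

Extend $\omega$ from a compact interval to a uniformly convex function on $\R$ with $\omega''$ bounded, and let $L$ be its Legendre transform. The entropy solution of \eqref{whitham} is $K=\Theta_X$, where
\begin{equation}\label{HL}
\Theta(X,T)=\min_c\,\big[\Theta_0(X-cT)+TL(c)\big].
\end{equation}
Let $S(X,T)$ be the set of wavenumbers $L'(c)$ at minimizers $c$, and put $S(X,0)=\{K_0(X)\}$. We use the following standard facts \cite{CS}. The map $S$ is upper semicontinuous and is unchanged if \eqref{HL} is restarted at an intermediate time. At continuity points of $K$ it equals $\{K\}$, and at an ordinary shock point it consists of the two traces. There are at most countably many points with $\#S\ge3$; we call them \emph{collisions}.

We say that $u^\eps$ \emph{follows $K$ at $(X,T)$} if, whenever $\eps_n\to0$ and $\eps_nz_n\to(X,T)$, a subsequence of $u^{\eps_n}(z_n+\cdot)$ converges locally uniformly to an element of $\F(S(X,T))$. Away from shocks, this says that $u^\eps$ is locally a wave train with the predicted wavenumber. At a shock, it says that the transition layer is exactly the predicted sink.

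\begin{definition}
A triple $k_1>k_2>k_3$ \emph{merges} if the following holds. Let $u$ be an entire solution which, as $t\to-\infty$, is uniformly asymptotic to two approaching sinks
\[
U_{12}(\theta_1,\theta_2)+U_{23}(\theta_2,\theta_3)-\phi(\theta_2;k_2)
\]
with affine phases $\theta_j$. Then all limits of its translates with $t\to+\infty$ lie in $\F(\{k_1,k_3\})$. A set is \emph{admissible} if it has at most two elements or is a merging triple.
\end{definition}

\begin{theorem}[Validity through Strong Shocks]\label{T:main}
Assume (H1) and (H2), and let $J\subset I$ be a compact interval. There are $\delta_*>0$ and, for each admissible $\Sigma\subset J$, a radius $\rho(\Sigma)>0$ with the following property. Let $K_0:\R\to J$ be uniformly continuous and let $0<T_0\le\infty$. Suppose that at each collision with $T<T_0$ the set $S(X,T)$ lies in the open $\rho(\Sigma)$-neighborhood of some admissible $\Sigma$. Then all solutions with data \eqref{data} follow $K$ at every point of $\R\times(0,T_0)$ that is not a collision.
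\end{theorem}

There is no restriction on the amplitude of $K_0$ or the strength of the shocks, and $\delta_*$ does not depend on $\eps$. The birth of shocks, interactions of weak shocks, and the absorption of weak shocks by a strong one require only spectral information. A nonlinear hypothesis enters only when two strong shocks meet, and there it cannot be dropped.

\begin{proposition}\label{P:counter}
Suppose that \eqref{rd} satisfies (H1) and (H2), with $\omega\ne0$ and $\omega'>0$ on $I$. After shrinking $I$, one can append components to \eqref{rd} so that (H1) and (H2) still hold with the same $\omega$, but, for some smooth monotone $K_0$ with a single collision, the solutions fail to follow $K$ on an open set.
\end{proposition}

For weakly dispersive families, all assumptions on sinks and collisions can be removed.

\begin{theorem}[Unconditional Validity]\label{T:weak}
Let $f$, $\phi$ and $\omega$ depend smoothly on a parameter $\beta$. Suppose that at $\beta=0$ the wave trains with $k\in I$ are diffusively spectrally stable, $\partial_k^2\omega=0$ and $\partial_\beta\partial_k^2\omega>0$. Let $J\subset I$ be a compact interval. For each sufficiently small $\beta>0$ there is $\delta_*>0$ such that, for every uniformly continuous $K_0:\R\to J$, all solutions with data \eqref{data} follow $K$ at every point with $T>0$ and $\#S(X,T)=1$.
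\end{theorem}

An example is the complex Ginzburg--Landau equation $A_t=A_{xx}+A-(1-i\beta)|A|^2A$. Here $\omega=\beta(k^2-1)$, and $J$ may be any compact subinterval of $(0,1/\sqrt3)$, the positive half of the Eckhaus band.

Returning to the setting of \cite{JP}, we obtain a large-data counterpart of the result there.

\begin{corollary}\label{C:sub}
Let $K_0$ have mean $\bar k$ and period $2\pi/\bar k$. Suppose that Theorem \ref{T:weak} applies, or that Theorem \ref{T:main} applies with $T_0=\infty$. For all large $N$, every $2\pi N/\bar k$-periodic solution satisfying \eqref{data} with $\eps=1/N$ converges exponentially, as $t\to\infty$, to a wave train. Its wavenumber tends to $\bar k$ as $N\to\infty$, and equals $\bar k$ in the setting of Theorem \ref{T:weak}.

If $K_0\in C^1$ and $(\omega'\circ K_0)'$ takes each negative value at most twice per period, then there are no collisions. For such data, of any amplitude, (H1) and (H2) suffice.
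\end{corollary}

\begin{remark}
The proofs use compactness and give no rate in $\eps$. We do not treat $k=0$ or inflection points of $\omega$, and we do not verify (H2) for strong sinks in a specific model.
\end{remark}

The main difficulty is that \eqref{rd} has no comparison principle, while a shock passes through all intermediate scales as it forms. We show that an entropy inequality forces the phase to satisfy \eqref{HL} at every large scale, with errors that are summable over dyadic scales. This lets us carry the set $S(X,T)$ down to the scale of a wavelength. Liouville theorems then identify every microscopic limit as a wave train or a weak sink. Once a sink is strong, it is described by gluing together two solutions that do not feel it.

Several ideas are borrowed. Appendix \ref{A:HL} adapts the single entropy argument of De Lellis, Otto and Westdickenberg \cite{DOW}, which Lamy and Otto \cite{LO} made quantitative and iterated over scales. The use of linear Liouville theorems follows Avellaneda and Lin \cite{AL}, and Lemma \ref{L:liou} is a parabolic analogue of results in \cite{KP}. Comparing solutions at points of equal phase, and using exponential weights for sinks, come from \cite{DSSS,SS}. For viscous conservation laws, related results on strong shocks and on entire solutions are in \cite{GX,GS}.

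The paper is organized as follows. Section \ref{S:prelim} collects linear facts. Section \ref{S:phase} derives the phase equation and the approximate form of \eqref{HL}. Section \ref{S:class} classifies the microscopic limits. Section \ref{S:main} treats strong sinks and proves the two theorems and the corollary. The appendices contain the entropy argument and the proof of Proposition \ref{P:counter}.

\section{Preliminaries}\label{S:prelim}

Fix a compact interval $J_0\subset I$ containing $J$ in its interior. In the setting of Theorem \ref{T:weak}, diffusive stability persists on $J_0$ for small $\beta$, and the constants in Lemma \ref{L:slave} are uniform in $\beta$. In the setting of Theorem \ref{T:main} we put $\beta=1$. In both cases $\omega''$ is comparable to $\beta$.

\subsection{Local Closeness and Parabolic Estimates}

Let $\F$ be one of the sets $\W(J')$, with $J'$ compact, or $\F(\Sigma)$. These sets are translation invariant and compact under locally uniform convergence. A function $w(x)$ is \emph{$\delta$-close to $\F$ at $x_0$} if $|w-U(\cdot,0)|\le\delta$ on $|x-x_0|<1/\delta$ for some $U\in\F$. It is \emph{$\delta$-close} if this holds at every $x_0$. For a solution, closeness is understood at all times under consideration. A solution is \emph{ancient} if it is defined for $t\le0$.

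Bounded solutions have bounded derivatives for $t\ge1$. By Gaussian bounds, solutions of $v_t=Dv_{xx}+Bv$ with $B$ bounded satisfy
\begin{equation}\label{speed}
|v(\cdot,0)|\le W,\quad|(\log W)'|\le1\quad\Longrightarrow\quad|v(\cdot,t)|\le Ce^{c_*t}W .
\end{equation}
Thus solutions of \eqref{rd} depend continuously on their data in the local topology. On the scale $(X,T)$, differences propagate at speed at most $c_*$, up to exponentially small errors. We enlarge $c_*$ so that it exceeds $|\omega'|$ on $J_0$.

Say that a pair $(B,W)$ on $\R\times[0,t_1]$ \emph{contracts by $q$} if $|v(\cdot,0)|\le W(\cdot,0)$ implies $|v(\cdot,t_1)|\le qW(\cdot,t_1)$.

\begin{lemma}\label{L:loc}
Let $B_n$ be uniformly bounded and $\log W_n$ uniformly Lipschitz. Suppose that for every sequence $x_n$, a subsequence of $(B_n(x_n+\cdot),W_n(x_n+\cdot)/W_n(x_n,0))$ converges locally uniformly to a pair that contracts by $1/4$. Then $(B_n,W_n)$ contracts by $1/2$ for large $n$.
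\end{lemma}

\begin{proof}
Otherwise, translate the point of failure to $x=0$ and normalize. The data converge weakly-$*$ and, by Gaussian bounds, the solutions converge locally uniformly for $t>0$. The limit violates the contraction by $1/4$.
\end{proof}

\subsection{Bloch Modes and a Linear Liouville Theorem}

Let $P=\partial_t-D\partial_x^2-f'(\Phi_{\vartheta,k})$. The critical Bloch eigenvalue gives a family of solutions of $Pv=0$, analytic for small $\nu\in\mathbb C$, of the form
\[
e^{\nu x+\lambda(\nu)t}q(\vartheta+kx-\omega t;\nu),\qquad\lambda(\nu)=-\omega'(k)\nu+d(k)\nu^2+O(\nu^3),\quad d(k)>0,
\]
with $q$ periodic; see \cite{DSSS}. We may normalize $q=\phi_\vartheta+\nu\phi_k+O(\nu^2)$. Let $v_m=v_m^{\vartheta,k}$ be the coefficient of $\nu^m$ in this family. Then $v_0=\partial_\vartheta\Phi$ and $v_1=\partial_k\Phi$. For $z=(x,t)$, $y=x-\omega't$ and $\vartheta'=\vartheta+kx-\omega t$, we have
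\begin{equation}\label{shift}
v_2^{\vartheta,k}(z+\cdot)=(\tfrac12y^2+dt)\,v_0^{\vartheta',k}+y\,v_1^{\vartheta',k}+v_2^{\vartheta',k}.
\end{equation}
Conjugation by an exponential weight replaces $i\xi$ by $i\xi\mp\nu$ in the spectral curves. Since the semigroups are analytic, there is $C_1$, uniform on $J_0$, such that for small $\nu>0$
\begin{equation}\label{conv}
|v(x,0)|\le e^{\mp\nu x}\quad\Longrightarrow\quad|v(x,t)|\le C_\nu\,e^{\mp\nu(x-\omega'(k)t)+C_1\nu^2t}.
\end{equation}

Let $Q=[-M,M]\times[-1,0]$, with $M$ at least several wavelengths. For $j\in\Z\times\Z_{\le0}$ let $w_j=c\langle j\rangle^{-3}$, normalized so that $\sum w_j=1$. Put $\mathcal V=\operatorname{span}(v_0,v_1)$.

\begin{lemma}\label{L:liou}
Let $v$ be an ancient solution of $Pv=0$ with polynomial growth. If
\[
\sum_jw_j\dist_{C(Q+j)}(v,\mathcal V)<\infty,
\]
then $v\in\operatorname{span}(v_0,v_1,v_2)$.
\end{lemma}

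\begin{proof}
Let $\Delta v=v(\cdot+2\pi/k,t)-v$ and pass to the frame of the wave train, where the evolution is a semigroup $e^{\mathcal Lt}$. The Bloch semigroups are bounded by $Ce^{-c\xi^2t}$. By Duhamel's formula, their $p$th derivatives in $\xi$ are bounded by $C\langle t\rangle^pe^{-c\xi^2t}$. Since $\Delta$ has symbol $e^{2\pi i\xi}-1$, the operator $\Delta^me^{\mathcal Lt}$ has norm $O(t^{p-(m-p)/2})$ on $L^2(\langle x\rangle^{2p}dx)$ for $m\ge p$, and by duality on $L^2(\langle x\rangle^{-2p}dx)$. For $p$ large and then $m$ large, it follows that
\[
\Delta^mv(t_0)=\Delta^me^{\mathcal Lt}v(t_0-t)\to0\qquad(t\to\infty).
\]
So $\Delta^{m-1}v$ is a periodic ancient solution of polynomial growth. By the spectral gap of $\mathcal L_0$, it is a multiple of $v_0$. As $\Delta^iv_i=(2\pi/k)^iv_0$, induction shows that $v$ is a finite combination of the $v_i$.

Suppose that the largest index present is $i\ge3$. Then $\Delta^{i-1}v=c\,v_1+c'v_0$ with $c\ne0$, and this grows like $|x-\omega't|$. Since $\Delta^2$ annihilates $\mathcal V$, the function $\Delta^{i-1}v$ is bounded near $j$ by the distances to $\mathcal V$ on boundedly many nearby boxes. This contradicts $\sum w_j|j_1-\omega'j_2|=\infty$.
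\end{proof}

\section{The Phase Equation}\label{S:phase}

\subsection{Nonlinear Decomposition}

The map $(\vartheta,k,a)\mapsto(\Phi_{\vartheta,k}+av_2^{\vartheta,k})(\cdot,0)$ is an injective immersion along the compact set $(\R/2\pi\Z)\times J_0\times\{0\}$. For $M$ large, it therefore gives an embedding near this set after taking finitely many averages against functions in $C_c^\infty(-M,M)$. A tubular projection yields a smooth circle-valued functional $\Pi$ of these averages with $\Pi(\Phi_{\vartheta,k}+av_2^{\vartheta,k})=\vartheta$.

For a solution $u$ close to $\W(J_0)$, let $\theta(x,t)$ be a continuous lift of $\Pi(u(x+\cdot,t))$. Set
\[
k=\theta_x,\qquad h=\theta_t+\omega(k)-d(k)k_x,\qquad r_z=u(z+\cdot)-\Phi_{\theta(z),k(z)} .
\]
The values of $\theta$, $k$, $k_x$ and $h$ at $(x,t)$ are smooth functionals of $u(x+\cdot,t)\in L^\infty(-M,M)$. For $h$ this uses \eqref{rd}. On wave trains, $\theta$ is the exact phase, and $k_x$, $h$ and $r_z$ vanish. We write $\|\cdot\|$ for the norm of $C(Q)$, and define
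\[
\M g(z)=\sum_{|j|_\infty\le R}w_j\,g(z+j),\qquad Q_R=\bigcup_{|j|_\infty\le R}(Q+j).
\]

We compare two solutions $u,\tilde u$ at points of equal phase. Define $\tilde z=(x+\sigma(z),t)$ by $\tilde\theta(\tilde z)=\theta(z)$, and evaluate quantities with a tilde at $\tilde z$.

\begin{lemma}\label{L:slave}
There is $C_0$ such that for each $\eta>0$ there are $R,C,\delta>0$ with the following property. Let $u$ and $\tilde u$ be $\delta$-close to $\W(J_0)$, the first on $[t-R-1,t]$ and the second for all real times. Put $\E(z)=\|r_z-\tilde r_{\tilde z}\|$ and $\mu=\sup_z\|\tilde r_z\|$. Then at time $t$
\begin{equation}\label{pair}
\begin{aligned}
\E&\le C_0|k_x-\tilde k_x|+\eta\M\E+C\mu|k-\tilde k|,\\
|h-\tilde h|&\le\eta\M\E+C\mu|k-\tilde k| .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
\emph{The linear estimate.} Dots denote linearizations at $\Phi_{\vartheta,k}$. By \eqref{shift}, the linearized phase of $v_2$ is $\frac12(x-\omega't)^2+dt$. So at the origin, $(\dot\theta,\dot k,\dot k_x)$ is the basis dual to $(v_0,v_1,v_2)$, and $\dot h$ annihilates all three modes.

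On $Q+j$, a function $v$ differs from an element of $\mathcal V$ by $\dot r_jv$. Adjacent boxes overlap in a segment on which $v_0,v_1$ are independent. Chaining boxes shows that if $\dot\theta v=\dot kv=0$ at the origin, then
\begin{equation}\label{chain}
|v(z)|\le C\langle z\rangle^4\sum_{|j|_\infty\le R}w_j\|\dot r_jv\|\qquad\text{on }Q_R .
\end{equation}
We claim that, for $R$ large depending on $\eta$, such $v$ satisfy
\begin{equation}\label{lin}
\|v-(\dot k_xv)v_2\|\le\eta\sum_{|j|_\infty\le R}w_j\|\dot r_jv\|+R\|Pv\|_{L^\infty(Q_R)} .
\end{equation}
If not, take counterexamples with $R\to\infty$ and left side equal to one. By \eqref{chain} and interior H\"older estimates, a subsequence converges to a solution as in Lemma \ref{L:liou}. The limit must equal $(\dot k_xv)v_2$, which is a contradiction. Note that the left side of \eqref{lin} controls $|\dot hv|$.

\emph{The nonlinear estimate.} Fix $z$ and put $v=r_z-\tilde r_{\tilde z}$ on $Q_R$. Chaining boxes gives $|\tilde r_{\tilde z}|\le C_R\mu$ there. If $G(k,r)$ is smooth and $G(k,0)=0$ for all $k$, then
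\[
G(k,r_z)-G(\tilde k,\tilde r_{\tilde z})=\partial_rG(k,0)v+O_R(\mathrm{Err}),\qquad\mathrm{Err}=\varsigma\|v\|_{C(Q_R)}+\mu|k-\tilde k|,
\]
where $\varsigma\to0$ as $\delta\to0$. Apply this to the functionals above and to $f(\Phi+r)-f(\Phi)$. Up to errors $O_R(\mathrm{Err})$, we find
\[
\dot\theta v=\dot kv=0,\quad Pv=0,\quad\dot k_xv=k_x-\tilde k_x,\quad\dot hv=h-\tilde h,\quad\dot r_jv=r_{z+j}-\tilde r_{\tilde z+j}.
\]
The point $\tilde z+j$ differs from the point matched with $z+j$ by $O_R(|k-\tilde k|+\|v\|_{C(Q_R)})$. By interior estimates, $z\mapsto\tilde r_z$ has Lipschitz constant $O(\mu)$. Hence $\|\dot r_jv\|=\E(z+j)+O_R(\mathrm{Err})$.

Subtract from $v$ an element of $\mathcal V$ of size $O_R(\mathrm{Err})$, so that \eqref{chain} and \eqref{lin} apply. For small $\delta$, the first gives $\mathrm{Err}\le C_R(\varsigma\M\E+\mu|k-\tilde k|)$. The second then gives \eqref{pair}.
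\end{proof}

Except in Step 4 of Proposition \ref{P:weaksink}, we take $\tilde u$ to be a wave train. Then $\mu=0$ and $\E=\|r_z\|$. We fix a small $\eta$, and call a solution \emph{slow} if it is $\delta$-close to $\W(J_0)$ with the corresponding $\delta$. By \eqref{pair}, a slow ancient solution with constant $k$ has $\E=0$, and so is a wave train.

Suppose that $|k-\bar k|\le a$. For a parameter $\kappa>0$, set
\begin{equation}\label{scale}
y=\kappa(x-\omega'(\bar k)t),\quad\tau=\kappa^2t,\quad\psi=\frac\kappa a\big(\theta-\bar kx+\omega(\bar k)t\big),\quad E=\frac{\E}{\kappa a}.
\end{equation}
Then $p=\psi_y=(k-\bar k)/a$ satisfies $|p|\le1$, and
\begin{equation}\label{scaled}
\psi_\tau+H(p)=G,\qquad|G-d(k)p_y|\le\eta\M E,\qquad E\le C_0|p_y|+\eta\M E,\qquad|G|+|p_y|\le CE .
\end{equation}
Here $H(0)=H'(0)=0$ and $H''(p)=(a/\kappa)\,\omega''(\bar k+ap)$. We always take $\kappa$ so small that the shifts in $\M$ have length at most one in the variables $(y,\tau)$.

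\subsection{Characteristics at All Scales}

For a point $z=(x,t)$, a time $r>0$ and a velocity $c$, define the defect
\[
e(z,r,c)=r^{-1}\big[\theta(x-cr,t-r)+rL(c)-\theta(x,t)\big].
\]
Define it in the same way for $\psi$, using the Legendre transform of $H$. The two definitions agree up to the change of variables and a constant factor.

\begin{lemma}\label{L:HL}
Suppose that \eqref{scaled} holds on a time slab, that $\eta$ is small, and that $\iint E^2\le A$ on unit squares. Then, with $\alpha=1/64$,
\[
\big|\min_ce(z,r,c)\big|\le Cr^{-\alpha}
\]
whenever $r\ge1$ and both times lie in the slab. The constant depends only on $A$, the bounds on $H''$ and $d$, and the constants in \eqref{scaled}.
\end{lemma}

The proof is in Appendix \ref{A:HL}. With a fixed choice of $a$ and $\kappa$, the lemma applies to all slow solutions in the original variables. The initial layer $t\le R+1$ is harmless because $\theta$ is Lipschitz.

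The \emph{incoming set} of a slow ancient solution is
\[
\In(u)=\big\{k:\ \liminf_{r\to\infty}e(z,r,\omega'(k))=0\big\}.
\]
It does not depend on $z$. Since $\partial_ce=L'(c)-\theta_x$, it is a nonempty subset of $[\inf\theta_x,\sup\theta_x]$.

\begin{lemma}\label{L:in}
(a) A slow ancient solution satisfies
\begin{equation}\label{key}
\dist\big(c,\omega'(\In(u))\big)^2\le C\big(|e(z,r,c)|+r^{-\alpha}\big),\qquad r\ge1 .
\end{equation}
The same holds in the variables \eqref{scale}, with $C$ depending only on the quantities in Lemma \ref{L:HL}.

(b) Let $u_n$ be slow on $[0,t_n]$ and let $\eps_n\to0$. Suppose that $\eps_n\theta_n(\cdot/\eps_n,0)\to\Theta_0$ locally uniformly and $\eps_n(x_n,t_n)\to(X,T)$ with $T>0$. Then $\eps_n\theta_n(\cdot/\eps_n)$ converges to the function \eqref{HL}, and every limit $u$ of $u_n((x_n,t_n)+\cdot)$ satisfies $\In(u)\subset S(X,T)$.
\end{lemma}

\begin{proof}
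Put $z'=z-r(c,1)$ and let $c'$ minimize $e(z',r,\cdot)$. Then
\[
e\big(z,2r,\tfrac{c+c'}2\big)=\tfrac12e(z,r,c)+\tfrac12e(z',r,c')-\Big[\tfrac{L(c)+L(c')}2-L\big(\tfrac{c+c'}2\big)\Big].
\]
By Lemma \ref{L:HL} and uniform convexity, $|c-c'|^2\le C(|e(z,r,c)|+r^{-\alpha})$. Moreover, the new defect is at most $\frac12e(z,r,c)+Cr^{-\alpha}$. Put $b=|e(z,r,c)|+r^{-\alpha}$ and iterate. We obtain velocities $c_i$ with
\[
|e(z,2^ir,c_i)|\le Cb\,2^{-i\alpha},\qquad|c_i-c|\le Cb^{1/2}.
\]
Letting $i\to\infty$ proves (a).

In (b), the convergence follows from Lemma \ref{L:HL}. Given $k\in\In(u)$, choose $r$ large with $b$ small for $c=\omega'(k)$. Run the iteration for $u_n$ until $2^ir\in[t_n/2,t_n]$. The final velocities accumulate at minimizers for $\Theta$ at $(X,T)$. Hence $\omega'(k)$ is within $Cb^{1/2}$ of $\omega'(S(X,T))$, and $b$ is arbitrarily small.
\end{proof}

By \eqref{key}, the property $\In(u)\subset\Sigma$, for closed $\Sigma$, passes to limits of translates.

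\section{Classification of Microscopic Limits}\label{S:class}

\subsection{Wave Trains}

A \emph{weak sequence} consists of ancient solutions $u_n$ that are $\delta_n$-close to $\W(J_0)$, where $\delta_n\to0$, together with numbers $\bar k_n$ and bounded $a_n>0$ such that
\[
|k-\bar k_n|\le a_n,\qquad\kappa_n:=\beta_na_n\to0 .
\]
We use the variables \eqref{scale}, in which $H''$ is bounded above and below. In \eqref{scaled} we may let $\eta=\eta_n\to0$ so slowly that the shifts in $\M$ tend to zero.

\begin{lemma}\label{L:comp}
Along a weak sequence, $E_n$ is uniformly bounded in $L^4$ on unit squares. For any translates, a subsequence of $(\psi_n-\psi_n(0),p_n)$ converges locally uniformly. The limit is a smooth ancient solution of
\[
\psi_\tau+H(\psi_y)=\mathfrak d(\psi_y)\psi_{yy},
\]
where $H$ and $\mathfrak d$ are limits of $H_n$ and $d(\bar k_n+a_n\,\cdot)$.
\end{lemma}

\begin{proof}
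Let $N<\infty$ be the supremum of the $L^4$ norms of $E$ on unit squares. Since $|p|\le1$ and $d(k)p_y$ is the derivative of a bounded function, the oscillation of $\psi$ on squares of side two is at most $C(1+\eta N)$.

Suppose first that the oscillation of $k$ on these squares is at most a small constant $\epsilon_0$. The interior $W^{2,1}_4$ estimate \cite{LSU} bounds $\psi_{yy}$ in $L^4$ by $C(1+\eta N)$. By \eqref{scaled}, $N\le C+C\eta N$, so $N\le C$. The embedding of $W^{2,1}_4$ gives H\"older bounds for $p$, and $G-d(k)p_y\to0$ in $L^4_{\rm loc}$. This proves the lemma if $a_n\to0$.

If $a_n$ stays away from zero, let $\kappa_n'\ge\kappa_n$ be the smallest parameter in \eqref{scale} for which the oscillation condition holds. Then $\kappa_n'\to0$, since $\delta_n\to0$, and the preceding argument applies with $\kappa_n'$. If $\kappa_n'/\kappa_n\to\infty$, then $H\to0$ in this scaling. Centering where the oscillation is nearly $\epsilon_0$, we obtain a nonconstant bounded ancient solution of $p_\tau=(\mathfrak d(p)p_y)_y$. This contradicts Nash's H\"older estimate. Thus $\kappa_n'\le C\kappa_n$, and the bounds transfer to the original scaling.
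\end{proof}

In the original variables, Lemma \ref{L:comp} says that on unit squares
\begin{equation}\label{L4}
\iint\E^4\,dx\,dt\le C\beta a^5 .
\end{equation}

\begin{lemma}\label{L:range}
Along a weak sequence, $\sup k-\sup\In(u_n)$ and $\inf\In(u_n)-\inf k$ are $o(a_n)$.
\end{lemma}

\begin{proof}
Center at points where $p_n$ is within $o(1)$ of its supremum. The limit $p$ attains its maximum $q$, so $p\equiv q$ by the strong maximum principle. For the limit, $e(0,r,H'(q))=0$ for all $r$. By the scaled form of \eqref{key}, whose constants are uniform by Lemma \ref{L:comp}, the distance from $q$ to $(\In(u_n)-\bar k_n)/a_n$ tends to zero. The infimum is treated in the same way.
\end{proof}

\begin{proposition}\label{P:wt}
(a) Assume (H1) and let $k_0$ be interior to $J_0$. There is $\delta_1>0$ such that an ancient solution that is $\delta_1$-close to $\W(k_0)$ and has $\#\In(u)=1$ is a wave train. For each $\eta>0$ there is $\delta>0$ such that data $\delta$-close to $\W(k_0)$ give solutions that are $\eta$-close to $\W(k_0)$ for all $t\ge0$.

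(b) In the setting of Theorem \ref{T:weak} there is $\delta_1>0$ such that the following holds for all small $\beta>0$. An ancient solution that is $\delta_1$-close to $\W(J_0)$ and has $\#\In(u)=1$ is a wave train. There is $\delta>0$ such that data $\delta$-close to $\W(J)$ give solutions that are $\delta_1$-close to $\W(J_0)$ for all $t\ge0$.
\end{proposition}

\begin{proof}
Counterexamples to either classification would form a weak sequence with $a_n=\sup k-\inf k>0$. Lemma \ref{L:range} would then give $a_n=o(a_n)$.

In case (b), Lemmas \ref{L:comp} and \ref{L:range} also let us choose $\delta_1$ so that, for small $\beta$, the following holds. Ancient $\delta_1$-close solutions with $\In(u)\subset J$ satisfy \eqref{L4} and have $k$ in a fixed compact subset of the interior of $J_0$. By \eqref{L4} and compactness, they are $\delta_1/2$-close to $\W(J_0)$ once $\beta$ is small enough.

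Now suppose that one of the stability statements fails along data with $\delta\to0$. In (a) we may assume $\eta\le\delta_1$. The exit times $t_n$ tend to infinity by continuous dependence. Translate so that closeness fails at $x=0$ at a time in $[t_n,t_n+1]$. With $\eps_n=1/t_n$, the rescaled initial phases converge, after subtracting constants and passing to a subsequence. Their limit has slope $k_0$ in case (a), and slopes in $J$ in case (b). By Lemma \ref{L:in}(b), the limit of $u_n(\cdot,t_n+\cdot)$ has incoming set $\{k_0\}$, or contained in $J$. It is therefore in $\W(k_0)$, or $\delta_1/2$-close to $\W(J_0)$. In case (b) we may take $\beta$ so small that the latter persists up to time one. In both cases this contradicts the exit.
\end{proof}

\subsection{Weak Sinks}

\begin{proposition}\label{P:weaksink}
Assume (H1) and (H2), and let $k_0$ be interior to $J_0$. After decreasing $\delta_1$, every entire solution that is $\delta_1$-close to $\W(k_0)$ and has $\In(u)=\{k_-,k_+\}$, with $k_->k_+$, belongs to $\F(\{k_-,k_+\})$.
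\end{proposition}

\begin{proof}
Suppose that $u_n$ are counterexamples with $\delta_n\to0$. Use \eqref{scale} with $\bar k=(k_-+k_+)/2$ and $a=\kappa=k_--k_+$. By Lemma \ref{L:range}, $|p|\le\frac12+o(1)$. Put $b=\omega''(k_0)$ and $d=d(k_0)$. Fix $\nu_0>0$ with $C_1\nu_0<b/4$ and $\nu_0\le b/(4d)$.

\emph{Step 1: shape.} Limits of translates solve $\psi_\tau+\frac b2\psi_y^2=d\psi_{yy}$. By the Cole--Hopf transformation and Widder's representation of positive ancient solutions of the heat equation \cite{W},
\[
e^{-b\psi/2d}=\int e^{-\frac b{2d}(qy-\frac b2q^2\tau)}\,dm(q)
\]
for a positive measure $m$. For $q\in\operatorname{supp}m$ we have $e(0,r,bq)\to0$ as $r\to\infty$. So \eqref{key} gives $\operatorname{supp}m\subset\{\pm\frac12\}$. Thus the limit $p$ is $\pm\frac12$ or a translate of
\[
p_*(y)=-\tfrac12\tanh(by/4d).
\]
All such transitions go downward, so for large $n$ there is at most one at each time. The existence of a transition is open and closed in time. One must be present, since the range of $k$ spans $\In(u_n)$. Hence there are Lipschitz curves $\gamma_n$ such that, uniformly,
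\[
\gamma_n'\to0,\qquad p_n-p_*(y-\gamma_n(\tau))\to0 .
\]

\emph{Step 2: exponential tails.} Fix a large $n$. A limit of translates with $y-\gamma\to+\infty$ has incoming set $\{k_+\}$, so it is a wave train. Let $x=\Gamma(t)$ be the curve $y=\gamma(\tau)+l$. In this step $o(1)$ refers to $l\to\infty$. Then $u$ is $o(1)$-close to $\W(k_+)$ at points to the right of $\Gamma-2$, and $\Gamma'\ge\omega'(k_+)+ab/4$. Put $W=e^{-\nu_0a(x-\Gamma(t))}$.

Let $u_+$ be the solution that at time $t_0$ equals $u$ on $x\ge\Gamma(t_0)-2$, and equals a matching wave train to the left. By Proposition \ref{P:wt}, it stays $o(1)$-close to $\W(k_+)$. Set $w=\chi(x-\Gamma)(u-u_+)$, where $\chi$ increases smoothly from $0$ to $1$ on $[0,1]$. Then $w(t_0)=0$.

As long as $|w|\le W$, we have $u-u_+=o(1)$ on $x\ge\Gamma-2$. Indeed, on a long window both solutions are near translates of one wave train, and they are near each other at its right end. Thus
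\[
w_t=Dw_{xx}+Bw+o(1)W,
\]
with $B$ locally within $o(1)$ of the linearization at a wave train. By \eqref{conv} and Lemma \ref{L:loc}, $(B,W)$ contracts by $1/2$ over a fixed time. So $|w|\le o(1)W$ for all $t\ge t_0$.

Letting $t_0\to-\infty$ gives an entire solution $u_+$ with $|u-u_+|\le CW$ to the right of $\Gamma$. Backward rays with velocities near $\omega'(k_+)$ move away from $\Gamma$ to the right, and along them the two phases differ by a bounded amount. So $\In(u_+)\subset\In(u)$. This forces $\In(u_+)=\{k_+\}$, and $u_+$ is a wave train. The left side is analogous. We obtain affine functions $\psi^\pm_n$ with slopes $\mp\frac12$ such that
\[
N_n^\pm=\sup e^{\pm\nu_0(y-\gamma_n)}|\psi_n-\psi_n^\pm|<\infty .
\]

\emph{Step 3: uniform tails.} We use the following observation twice. Suppose that
\begin{equation}\label{zeta}
|\zeta_\tau+b_n\zeta_y-d\zeta_{yy}|\le o(1)(\M E+|\zeta_y|+|\zeta_{yy}|),\qquad E\le C|\zeta_{yy}|+o(1)(\M E+|\zeta_y|).
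\end{equation}
Assume that $b_n$ is uniformly bounded, $E$ is bounded for each $n$, and $|\zeta|\le W_n$ with $\log W_n$ uniformly Lipschitz. Apply the absorption argument of Lemma \ref{L:comp} with the weight $W_n+\epsilon$, and let $\epsilon\downarrow0$. This shows that $\zeta$ and $E$ are $O(W_n)$ in $W^{2,1}_4$ and $L^4$ on unit squares. So, after normalizing at points where $|\zeta|\ge W_n/2$, we obtain a nonzero entire solution of the limiting drift-diffusion equation, dominated by the limiting weight.

By \eqref{scaled}, $\zeta=\psi-\psi^+$ satisfies \eqref{zeta} with $b_n=(H(p)-H(-\frac12))/(p+\frac12)$. Suppose that $N_n^+\to\infty$. Since $|\zeta_y|\le2$, the near-maximizers in $N_n^+$ have $y-\gamma_n\to+\infty$. The limit then solves $\zeta_\tau-\frac b2\zeta_y=d\zeta_{yy}$ with $|\zeta|\le Ce^{-\nu_0y}$. Comparison with the solution $e^{-\nu_0y-(\nu_0b/2-d\nu_0^2)\tau}$, which decays in time, gives $\zeta=0$. This is a contradiction, so $N_n^\pm$ are bounded.

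The asymptotes of $\int p_*$ cross at $y=0$. It follows that $\gamma_n$ is uniformly within $o(1)$ of the line $\psi_n^-=\psi_n^+$.

\emph{Step 4: uniqueness.} Choose a sink solution $\tilde u_n$ with the same lifted asymptotic phases $\psi_n^\pm$. By (H2) these form a weak sequence, with the same incoming sets, so Steps 1--3 apply to them. Hence the displacement $\sigma$ of Lemma \ref{L:slave} is $O(e^{-\nu_0|y-\gamma_n|})$. Moreover, $p-p_*(y-\gamma_n)$ and $\tilde p-p_*(y-\gamma_n)$ tend to zero uniformly.

Chaining boxes bounds $\|\tilde r_z\|$ by a nearby $L^4$ average, so \eqref{L4} gives $\mu\le Ca^{5/4}=o(a)$. Differentiating $\theta(x,t)=\tilde\theta(x+\sigma,t)$ gives
\[
k-\tilde k=\tilde k\sigma_x,\qquad\theta_t-\tilde\theta_t=\tilde k\sigma_t,\qquad k_x-\tilde k_x=\tilde k\sigma_{xx}+O(\mu|\sigma_x|).
\]
Insert these in \eqref{pair}, with $\eta\to0$ so slowly that $C\mu/a\to0$. Then $\zeta=\sigma$ satisfies \eqref{zeta} with $b_n=bp_*(y-\gamma_n)+o(1)$.

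Let $\lambda=b/(4d)$, $m=\nu_0/\lambda\le1$ and $W=\operatorname{sech}^m(\lambda y)$. Direct computation gives
\[
dW''-bp_*W'=d\lambda^2\big[(m^2-2m)\tanh^2(\lambda y)-m\operatorname{sech}^2(\lambda y)\big]W\le-d\lambda^2mW .
\]
Suppose that $\sigma\not\equiv0$, and normalize at near-maximizers of $|\sigma|/W(y-\gamma_n)$. The limit is a nonzero entire solution dominated by $W$, or by one of its limits at infinity. Comparison with $e^{-d\lambda^2m\tau}W$ excludes this. So $\sigma\equiv0$, and \eqref{pair} gives $u_n=\tilde u_n$, a contradiction.
\end{proof}

\section{Nonlinear Validity}\label{S:main}

\subsection{Strong Sinks}

Let $\Sigma=\{k_1>\dots>k_m\}$. Data that are $\delta$-close to $\F(\Sigma)$, with $\delta$ small, consist of stretches near wave trains, separated by cores. The cores are at mutual distance of order at least $1/\delta$, and the wavenumber drops across each one. So there are at most $m-1$ cores. If there are fewer, the data are close to $\F(\Sigma')$ for a proper subset $\Sigma'$.

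Suppose that $m\in\{2,3\}$ and that there are cores at $x_1<\dots<x_{m-1}$. Put $l=|\log\delta|^{1/2}$, $x_0=-\infty$ and $x_m=\infty$. Define \emph{outer solutions} $u_j$ as follows. Initially $u_j=u$ on $[x_{j-1}+l,x_j-l]$. Outside this interval, $u_j$ equals the asymptotic wave train, of wavenumber $k_j$, of the sink that approximates $u$ at the adjacent core. By Proposition \ref{P:wt}, $u_j$ stays $o(1)$-close to $\W(k_j)$ for all time, as $\delta\to0$.

Lift the phases $\theta_j$ of $u_j$ to match those of the approximating sinks. The equation $\theta_j=\theta_{j+1}$ defines a curve $x=\gamma_j(t)$, whose speed is within $o(1)$ of the Rankine--Hugoniot speed. With $\chi=\chi(\vartheta_--\vartheta_+)$, let
\[
V_j=U_{j,j+1}-(1-\chi)\phi(\vartheta_-;k_j)-\chi\,\phi(\vartheta_+;k_{j+1})
\]
be the localized part of the sink. For small $\nu>0$, set
\[
u_\app=u_1+\sum_{j<m}\big[\chi(\theta_j-\theta_{j+1})(u_{j+1}-u_j)+V_j(\theta_j,\theta_{j+1})\big],\qquad W=\sum_{j<m}e^{-\nu|x-\gamma_j(t)|}.
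\]

\begin{proposition}\label{P:glue}
(a) We have $|u-u_\app|\le\eta W$ for $t\ge1$, as long as $\gamma_2-\gamma_1\ge\Lambda$ in the case $m=3$. Here $\eta\to0$ as $\delta\to0$ and $\Lambda\to\infty$.

(b) Let $m=2$. There is $\eta_0>0$ with the following property. Given entire outer solutions $u_j$ that are $\eta_0$-close to $\W(k_j)$, at most one entire solution satisfies $|u-u_\app|\le\eta_0W$.
\end{proposition}

\begin{proof}
Let $\nu_1\in(0,1]$ be a decay rate for the $V_j$, and take $\nu<\nu_1/2$. At $t=1$ and within $2l$ of a core, $|u-u_\app|\le C(\delta+e^{-\nu_1l})$. Farther out, \eqref{speed} applies to $u-u_j$. Together these give $|u-u_\app|\le o(1)W$ at $t=1$.

The residual of $u_\app$ in \eqref{rd} is $O(\sum_je^{-\nu_1|x-\gamma_j|})$, because each $u_j$ is an exact solution. It also tends to zero uniformly, because all local limits of $u_\app$ lie in $\F(\Sigma)$. So it is $o(1)W$. Therefore $w=u-u_\app$ solves
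\[
w_t=Dw_{xx}+Bw+o(1)W,\qquad B=f'(u_\app)+O(|w|).
\]
When $w$ is small, the local limits of $(B,W)$ are of two kinds. The first is a sink with its weight. The second is a wave train with a weight that is a sum of at most two exponentials, each decaying away from an adjacent core and moving with it. The group velocities point toward the cores, by convexity of $\omega$. So by (H2), \eqref{conv} and linearity, all these limits contract by $1/4$ over a suitable fixed time $t_1$. Lemma \ref{L:loc} gives
\[
\sup|w(t+t_1)/W|\le\tfrac12\sup|w(t)/W|+o(1)
\]
as long as $w/W$ is small, and \eqref{speed} controls the intermediate times. This proves (a). In (b), the difference of two solutions obeys the same inequality without the last term, so it vanishes.
\end{proof}

\begin{lemma}\label{L:merge}
Let $\Sigma$ be a merging triple, and let $t_c$ be the time at which $\gamma_2-\gamma_1$ reaches a fixed large value $\Lambda$. Given $\delta'>0$, for all small $\delta$ there is $s\in[0,1/\delta]$ such that $u(t_c+s)$ is $\delta'$-close to $\F(\{k_1,k_3\})$.
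\end{lemma}

\begin{proof}
Take any sequence of solutions with $\delta\to0$, and center it at $(\gamma_1(t_c),t_c)$. The outer solutions converge to wave trains. By Proposition \ref{P:glue}(a), the limit $u_*$ is asymptotic to two approaching sinks as $t\to-\infty$. Since $\Sigma$ merges, $u_*(s)$ is $\delta'/2$-close to $\F(\{k_1,k_3\})$ for some $s$. This transfers to the sequence at bounded distances from the center. At distances tending to infinity, the solutions are $o(1)$-close to $\W(\{k_1,k_3\})$ at time $t_c$, and continuous dependence applies.
\end{proof}

\subsection{From Local to Global}

\begin{proposition}\label{P:local}
For each admissible $\Sigma\subset J$ there is $\delta(\Sigma)>0$ with the following property. Let $\eps_n\to0$, and let $u_n(0)$ be $\delta(\Sigma)$-close to $\F(\Sigma)$, with cores at positions $O(1/\eps_n)$. Suppose that the local wavenumbers $k(\cdot/\eps_n,0)$, which are defined away from the cores, converge weakly-$*$ to $K_0\in L^\infty$. Then $u_n$ follows the entropy solution with data $K_0$ at every point with $T>0$ that is not a collision.
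\end{proposition}

\begin{proof}
We may pass to subsequences throughout. If $\#\Sigma=1$, the solutions stay $\delta_1$-close by Proposition \ref{P:wt}. By Lemma \ref{L:in}(b), each limit of translates has $\In(u)\subset S(X,T)$. Propositions \ref{P:wt} and \ref{P:weaksink} place it in $\F(S(X,T))$.

Let $\#\Sigma=m\ge2$. By induction we may assume that there are $m-1$ cores. After subtracting a common multiple of $2\pi$, the rescaled outer phases converge to solutions $\Theta_j$ of \eqref{HL}, with sets $S_j$ near $k_j$. Initially $\min_j\Theta_j$ has derivative $K_0$. Since \eqref{HL} commutes with minima,
\[
\Theta=\min_j\Theta_j,\qquad S=\bigcup\{S_j:\Theta_j=\Theta\}.
\]

Suppose that $m=2$. Where only $\Theta_j$ attains the minimum, $u_n-u_{n,j}\to0$ by Proposition \ref{P:glue}(a), and the first case applies to $u_{n,j}$. Now consider a point with $\Theta_1=\Theta_2$ that is not a collision. Then $S_j=\{k_j'\}$, so the translates of the outer solutions converge to wave trains with wavenumbers $k_j'$.

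If $\theta_1-\theta_2$ is unbounded at the base points, the limit of $u_n$ is one of these wave trains. Otherwise the limit satisfies $|u-u_\app|\le\eta_0W$, with affine phases. So does the sink solution $U'(\theta_1,\theta_2)$ for the pair $(k_1',k_2')$, by the continuity in (H2), provided $\delta(\Sigma)$ is small. By Proposition \ref{P:glue}(b), the two coincide.

Suppose that $m=3$. The curves $\gamma_1,\gamma_2$ approach each other at a rate bounded below. Let $(X_c,T_c)$ be the rescaled limit of $(\gamma_1(t_c),t_c)$. For $T<T_c$ the preceding argument applies near each curve. Near points $(X,T_c)$ with $X\ne X_c$, we have $u_n-u_{n,j}\to0$ for $j=1$ or $3$, by \eqref{speed}. If $T_c>0$, the point $(X_c,T_c)$ is a collision.

For $T>T_c$, apply Lemma \ref{L:merge} with $\delta'=\delta(\{k_1,k_3\})$ and restart at time $t_c+s$. At that time the local wavenumbers converge weakly-$*$ to $K(\cdot,T_c)$, so the case $m=2$ applies.
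\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Using (H2), choose $\rho(\Sigma)$ so that all wave trains and sinks with wavenumbers within $\rho(\Sigma)$ of $\Sigma$ are $\delta(\Sigma)/2$-close to $\F(\Sigma)$. Cover $J$ by finitely many of the open $\rho(\{k\})$-neighborhoods, and take $\delta_*$ smaller than a quarter of each corresponding $\delta(\{k\})$.

Fix $T_1<T_0$ and a region
\[
\mathcal D=\{|X|\le A-(c_*+1)T,\ 0\le T\le T_1\}.
\]
Call a point of $\mathcal D$ with $T>0$ \emph{bad} if it is not a collision and $u^\eps$ does not follow $K$ there. Suppose that bad points exist, and let $(X_*,T_*)$ be a point of their closure with least time. By hypothesis and upper semicontinuity, there is an admissible $\Sigma$ such that $S$ lies in the $\rho(\Sigma)$-neighborhood of $\Sigma$ near $(X_*,T_*)$.

Suppose that $T_*>0$. Choose $T'<T_*$ so close to $T_*$ that the backward cone of speed $c_*+1$ from $(X_*,T_*)$ to time $T'$ stays in this neighborhood, and so that no collision occurs at time $T'$. Choose continuity points $X_1<X_2$ of $K(\cdot,T')$ in the base of this cone, enclosing the base of the cone of speed $c_*$ in their interior.

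At time $T'$, the solutions follow $K$ at every point of $[X_1,X_2]$. Hence, along any sequence $\eps_n\to0$, they are eventually $\delta(\Sigma)$-close to $\F(\Sigma)$ there, and their local wavenumbers converge almost everywhere to $K(\cdot,T')$. Continue them beyond $X_1$ and $X_2$ by matching wave trains. Proposition \ref{P:local} applies to the modified data. By \eqref{speed}, the modification has no effect near $(X_*,T_*)$. So there are no bad points near $(X_*,T_*)$, a contradiction.

If $T_*=0$, take $\Sigma$ to be a singleton from the finite cover. Make $K_0$ constant outside a small neighborhood of $X_*$, keeping the same perturbation in \eqref{data}. The initial phase is $\eps^{-1}\Theta_0(\eps x)+O(1)$, so Proposition \ref{P:local} gives the same contradiction. Since $A$ and $T_1$ are arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:weak}]
For small $\delta_*$ and $\eps$, Proposition \ref{P:wt}(b) keeps $u^\eps$ $\delta_1$-close to $\W(J_0)$ for all time. By Lemma \ref{L:in}(b), limits of translates have $\In(u)\subset S(X,T)$. If $\#S=1$, they are wave trains with that wavenumber.
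\end{proof}

\begin{proof}[Proof of Corollary \ref{C:sub}]
Since $\Theta_0-\bar kX$ is bounded, $S(X,T)\to\{\bar k\}$ uniformly as $T\to\infty$. In the setting of Theorem \ref{T:main}, choose a large $T$ without collisions. For large $N$, periodicity and (H2) show that $u(NT)$ is as close to $\W(\bar k)$ as we wish. By Proposition \ref{P:wt}(a) it remains so. In the setting of Theorem \ref{T:weak}, the solution is $\delta_1$-close for all time, and its mean wavenumber remains $\bar k$.

In both cases a limit of translates as $t\to\infty$ is periodic in $x$. Its incoming set therefore consists of its mean wavenumber, so it is a wave train. Exponential convergence follows from the spectral gap at fixed $N$, as in \cite[Proposition 1.3]{JP}.

For the last assertion, write \eqref{HL} as a minimum over $Y=X-cT$. Two minimizers are at most one period apart. Otherwise, moving each one period toward the other would lower the sum of their values, by strict convexity of $L$. Three minimizers would thus give five solutions of $Y+T\omega'(K_0(Y))=X$ within one period. By Rolle's theorem, $(\omega'\circ K_0)'$ would take the value $-1/T$ four times.
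\end{proof}

\appendix
\section{The Approximate Hopf--Lax Formula}\label{A:HL}

\begin{proof}[Proof of Lemma \ref{L:HL}]
Write $Z=(y,\tau)$, and let $L$ now denote the Legendre transform of $H$. Averaging \eqref{scaled} in $y$ gives
\begin{equation}\label{lip}
|\psi(Z)-\psi(Z')|\le C(1+|Z-Z'|).
\end{equation}
So it suffices to consider large $r$ and bounded $c$.

For $|q|\le1$, put $\mathcal U=\frac12(p-q)^2$ and $\mathcal Q=\int_q^p(s-q)H'(s)\,ds$. Then
\[
\mathcal U_\tau+\mathcal Q_y=((p-q)G)_y-p_yG .
\]
For small $\eta$, \eqref{scaled} gives $p_yG\ge2c_0E^2-c_0\M(E^2)$ with $c_0>0$. Let $\chi\ge0$ be Lipschitz and compactly supported away from the boundary of the slab. Let $o_\chi$ be its largest oscillation over distance one, and let $\Omega'$ be the unit neighborhood of $\Omega=\{\chi>0\}$. Then
\begin{equation}\label{ent}
\iint\mathcal U\chi_\tau+\big(\mathcal Q-(p-q)G\big)\chi_y\ge c_0\iint\chi E^2-Co_\chi\iint_{\Omega'}E^2 .
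\end{equation}
Taking for $\chi$ a cutoff at scale $\rho\ge2$ gives
\begin{equation}\label{diss}
\iint_{B_\rho}E^2\le C\rho\qquad\text{whenever $B_{3\rho}$ lies in the slab.}
\end{equation}

\emph{Lower bound.} Mollify $\psi$ at scale $\rho=r^{2/3}$. By Jensen's inequality and \eqref{diss}, $\psi^\rho_\tau+H(\psi^\rho_y)\le C\rho^{-1/2}$. Integrate along the segment with velocity $c$, after trimming a time $3\rho$ from each end. With \eqref{lip}, this gives $e\ge-Cr^{-1/3}$.

\emph{Upper bound.} Put $\Lambda=r^{1/2}$ and
\[
\psi_\Lambda(Z)=\inf_{Z'}\big(\psi(Z')+|Z-Z'|^2/\Lambda\big).
\]
By \eqref{lip}, $\psi_\Lambda$ is Lipschitz and $|\psi_\Lambda-\psi|\le C\Lambda$. Suppose that a smooth function with gradient $(q,b)$ touches $\psi_\Lambda$ from below, at distance at least $C\Lambda$ from the boundary. Let $Z_0$ be the corresponding minimizer. Then $|q|\le1$, $|b|\le C$, and
\[
g(Z):=\psi(Z)-\psi(Z_0)-(q,b)\cdot(Z-Z_0)\ge-|Z-Z_0|^2/\Lambda .
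\]
Use \eqref{ent} with
\[
\chi=\big(\Lambda^{1/2}-g-2|Z-Z_0|^2/\Lambda\big)_+ .
\]
The set $\Omega$ lies in the ball of radius $\Lambda^{3/4}$ about $Z_0$ and contains a ball of radius $c\Lambda^{1/2}$. Also $o_\chi\le C$. With $\epsilon=\Lambda^{-1/8}$, \eqref{diss} gives $\iint_{\Omega'}E^2\le C\epsilon^2|\Omega|$. On $\Omega$,
\[
\chi_y=q-p+O(\epsilon),\qquad\chi_\tau=b+H(p)-G+O(\epsilon).
\]
Let $\langle\cdot\rangle$ denote the mean over $\Omega$. From $\langle\chi_\tau\rangle=0$ and \eqref{ent},
\[
b+\langle H(p)\rangle=O(\epsilon),\qquad\big\langle\mathcal U\,(b+H(p))-\mathcal Q\,(p-q)\big\rangle\ge-C\epsilon .
\]
By uniform convexity,
\[
\mathcal Q\,(p-q)-\mathcal U\,(H(p)-H(q))=(p-q)\int_q^p\big(s-\tfrac{p+q}2\big)H'(s)\,ds\ge c(p-q)^4 .
\]
Hence
\[
(b+H(q))\langle\mathcal U\rangle\ge c\langle(p-q)^4\rangle-C\epsilon .
\]
If $b+H(q)\le0$, this gives $\langle|p-q|\rangle\le C\epsilon^{1/4}$, and then $b+H(q)\ge-C\epsilon^{1/4}$.

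Thus $\psi_\Lambda$ is a viscosity supersolution of $\psi_\tau+H(\psi_y)=-Cr^{-1/64}$. Compare it with the Hopf--Lax solution, after trimming a time $C\Lambda$ from each end. This gives $\min_ce\le Cr^{-1/64}$.
\end{proof}

\section{Failure after a Strong Collision}

\begin{proof}[Proof of Proposition \ref{P:counter}]
We append components that detect a collision and then ignite a front. Fix a compact interval $J\subset I$ and interior points $k_1>k_2>k_3$. Let $K_0$ decrease smoothly from $k_1$ to $k_2$ and, after a long plateau, to $k_3$. On each step, let $(\omega'\circ K_0)'$ take each negative value at most twice. As in the proof of Corollary \ref{C:sub}, each step forms a single shock. For a long plateau, $K$ then consists of two shocks between constant states for some time before its only collision $(X_c,T_c)$. Take unperturbed data in \eqref{data}. By Theorem \ref{T:main}, Proposition \ref{P:glue} applies from a time before $T_c$, with $\delta\to0$ as $\eps\to0$.

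The \emph{history} of an entire solution is its restriction to $\{x=0,\ t\le0\}$. Let $\mathcal H$ be the compact set of histories of wave trains and sinks with wavenumbers in $J$. Center $u^\eps$ at the time when the two cores are a distance $\Lambda$ apart, and at the position $\Lambda$ to the left of the left core. Let $\mathcal C_\Lambda$ be the compact set of histories of the limits as $\eps\to0$.

Both cores move to the right. So these histories display each of the three wave trains for a time of order $\Lambda$. The three minimal temporal periods $2\pi/|\omega(k_j)|$ are distinct, whereas the periodic time traces in one set $\F(\{k_-,k_+\})$ have at most two minimal periods. By compactness and (H2), $\mathcal C_\Lambda\cap\mathcal H=\emptyset$ for large $\Lambda$.

The moments $\int_{-\infty}^0e^{jt}u(0,t)\,dt$, $j\ge1$, determine a bounded continuous history. By compactness, finitely many of them, say $j\le m$, separate $\mathcal C_\Lambda$ from $\mathcal H$. Append to \eqref{rd} the equations
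\[
\partial_tY_j=\mu\,\partial_x^2Y_j-jY_j+u\quad(1\le j\le m),\qquad w_t=w_{xx}+g(w)+F(Y).
\]
For bounded entire solutions, $Y_j(0,0)$ differs from the $j$th moment by $O(\sqrt\mu)$. So for small $\mu$ the two sets of values of $Y$ remain disjoint. Let $F\ge0$ be smooth and bounded, zero near the values coming from $\mathcal H$, and very large near those coming from $\mathcal C_\Lambda$. Let $g$ be a globally Lipschitz bistable function, linear at infinity, with stable zeros $0$ and $1$ and $\int_0^1g>0$.

The wave trains and sinks with wavenumbers in the interior of $J$ lift to the new system with $w=0$. Their linearizations are triangular, and the new diagonal blocks decay exponentially. So (H1) and (H2) hold.

For small $\eps$, however, $F(Y)$ is very large on a box of fixed size near $(X_c,T_c)/\eps$. One unit of time later, $w\ge1$ on an interval whose length is as large as we wish. By comparison and the spreading theorem for bistable equations \cite{FM}, $\liminf_{\eps\to0}w\ge1$ in a cone $|X-X_c|<c(T-T_c)$. The solutions do not follow $K$ in this cone.
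\end{proof}

\end{document}
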